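\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\res}[1]{\xrightarrow{\,#1\,}}

\begin{document}

\title{Supercritical Spatial SIS Epidemics:\\ Truncation and the Mean-Field Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the truncation problem for oriented percolation and the contact process, the two standard spatial SIS epidemics. On $\Z^d$, for every $d\ge1$, if the infection probabilities or rates are not summable, then the epidemic restricted to a large finite range survives with probability close to one. No symmetry or regularity is assumed. We also prove that the critical value of either model on an infinite connected $\Delta$-regular graph is $(1+o(1))/\Delta$, uniformly in the graph, and we identify the limiting survival probability. On finite connected regular graphs with $n$ vertices and large degree, the same threshold separates extinction in time $O(\log n)$ from survival for time $\exp(n^{1-o(1)})$. The results come from one renormalization argument, which uses nothing about the geometry except a slow decay of the heat kernel.
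\end{abstract}

\section{Introduction}

\subsection{SIS Model}

In a Susceptible--Infected--Susceptible (SIS) epidemic, recovery gives no immunity. If the population is large and mixes homogeneously, the early stage of the epidemic resembles a branching process whose mean $\lambda$ is the basic reproduction number. In discrete time each individual is replaced by a Poisson$(\lambda)$ number of children. In continuous time each individual gives birth at rate $\lambda$ and dies at rate one. For $\lambda>1$, the branching process survives with a probability $\iota=\iota(\lambda)\in(0,1)$ given by
\[
1-\iota=e^{-\lambda\iota}\quad\text{(discrete time)},\qquad
\iota=1-1/\lambda\quad\text{(continuous time)}.
\]

When contacts are local, infected individuals form clusters and waste their contacts on one another. This paper shows that the branching prediction nevertheless holds, in great generality, once every individual has many possible contacts.

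\subsection{Spatial SIS Model}

Let $V$ be a countable set. A \emph{kernel} is a doubly stochastic matrix $Q=(Q(x,y))_{x,y\in V}$, and we write $\|Q\|=\sup_{x,y}Q(x,y)$. Given a kernel $P$ and $\lambda>0$, we consider two processes $\xi_t\subseteq V$ of infected sites.
\begin{itemize}
\item \emph{Oriented percolation.} For $t=0,1,\dots$, the bonds $(x,t)\to(y,t+1)$ are open independently with probability $1-e^{-\lambda P(x,y)}$. A site $y$ belongs to $\xi_{t+1}$ if some open bond leads from $\xi_t\times\{t\}$ to $(y,t+1)$.
\item \emph{Contact process.} An infected site $x$ infects $y$ at rate $\lambda P(x,y)$ and recovers at rate one.
\end{itemize}
We write $\xi^A_t$ for the process started from $A$, and
\[
s(A)=\PP(\xi^A_t\neq\emptyset\text{ for all }t),\qquad s(x)=s(\{x\}).
\]
On a simple $\Delta$-regular graph we take $P(x,y)=1/\Delta$ for neighbors $x,y$. Unless one model is named, every statement applies to both.

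\subsection{Main Results}

We address three questions.
\begin{enumerate}
\item[Q1.] If the total infection rate is infinite, can contacts of bounded range sustain the epidemic?
\item[Q2.] Where is the threshold on a general network of large degree, and how likely is survival above it?
\item[Q3.] How long does the epidemic last on a finite network?
\end{enumerate}

Q1 is known as the \emph{truncation problem}. Let $(p_y)_{y\in\Z^d}$ be nonnegative numbers. In $k$-truncated oriented percolation, where we assume $p_y\le1$, the bond $(x,t)\to(x+y,t+1)$ is open with probability $p_y\one_{\{|y|\le k\}}$. In the $k$-truncated contact process, $x$ infects $x+y$ at rate $p_y\one_{\{|y|\le k\}}$. Let $q_k$ be the survival probability when only the origin is infected initially.

\begin{thm}\label{thm:trunc}
Let $d\ge1$. If $\sum_{y\in\Z^d}p_y=\infty$, then $\lim_{k\to\infty}q_k=1$.
\end{thm}

The truncation problem originates in unoriented percolation; see \cite{SSV99,FdL06}, and \cite{HST26} for a recent approach to unoriented models through weighted isoperimetry. The oriented and contact process versions were taken up in \cite{vEdLV16}, where they were solved for $d\ge2$ and symmetric interactions along the coordinate axes. The case $d=1$ was left open. Affirmative answers were later given when $p_y$ does not tend to zero \cite{AHdLV17}, and under square non-summability conditions \cite{CdL22}. To our knowledge, the general problem has remained open, even for symmetric sequences on $\Z$. Theorem~\ref{thm:trunc} removes all the additional assumptions.

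Our answer to Q2 is that the shape of the network does not matter.

\begin{thm}\label{thm:regular}
For every $\lambda>1$ and $\eps>0$ there is a $\Delta_0$ such that, on every infinite connected $\Delta$-regular graph with $\Delta\ge\Delta_0$,
\[
\iota(\lambda)-\eps\le s(x)\le\iota(\lambda)\qquad\text{for all }x\in V.
\]
\end{thm}

The epidemic dies out when $\lambda<1$. Hence the critical infection rate per edge of the contact process, and the critical bond probability of oriented percolation, both equal $(1+o(1))/\Delta$ as $\Delta\to\infty$, uniformly over these graphs.

This asymptotic is classical for particular families: high-dimensional lattices \cite{HL81,Gri83,CD83}, spread-out lattices \cite{BDS89} and regular trees \cite{Pem92}. The proofs rely on the rarity of meetings between two random walks, on a Euclidean scaling limit, or on the tree structure. A general regular graph need offer none of these. It may, for instance, be tree-like in some regions and consist of near-cliques joined by a few edges in others. The absence of immunity is essential: for ordinary percolation, which corresponds to SIR epidemics, the relation $p_c\sim1/\Delta$ fails even for some transitive graphs of superlinear growth \cite{EH23}.

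For Q3, let $\tau=\inf\{t:\xi^V_t=\emptyset\}$.

\begin{thm}\label{thm:finite}
Let $G$ be a connected $\Delta$-regular graph with $n$ vertices.
\begin{enumerate}[(i)]
\item If $\lambda<1$, then $\EE\tau\le C(\lambda)\log n$.
\item If $\lambda>1$ and $\Delta\ge\Delta_0(\lambda)$, then
\[
\PP\bigl(\tau\le e^{\,n/(\log n)^{13}}\bigr)\le e^{-n/(\log n)^{13}}.
\]
\end{enumerate}
\end{thm}

Part (i) is standard and is included for comparison. Earlier lower bounds on $\tau$ for general graphs assume either an isoperimetric inequality \cite{GMT05}, or an infection rate per edge above the critical value of $\Z$ \cite{MMVY16,SV17}. Part (ii) needs no expansion and holds at rate $(1+\eps)/\Delta$. We do not determine whether the logarithmic factor can be removed.

\subsection{Connection to percolation}\label{ssec:perc}

Both models are described by oriented paths in space-time. For the contact process, one places arrows from $x$ to $y$ at rate $\lambda P(x,y)$ and recovery marks at rate one, and the infection follows paths that avoid the marks. We use three standard consequences; see \cite{Lig99}.

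First, the processes increase with the initial set and with the infection probabilities or rates.

Second, let $\zeta_t$ be the same model with the transposed kernel. Reversing time gives the duality
\begin{equation}\label{eq:dual}
\PP(\xi^B_t\neq\emptyset)=\PP(\zeta^V_t\cap B\neq\emptyset).
\end{equation}
In $\zeta$, the infection pressure on $x$ is $\lambda P\one_{\zeta_t}(x)$, where $Qv(x)=\sum_yQ(x,y)v(y)$.

Third, let the individuals of the branching process place their children independently according to $P$. Suppressing births onto occupied sites, together with their descendants, produces $\xi_t$. In particular $s(x)\le\iota(\lambda)$ for $\lambda>1$, and $\EE|\xi^A_t|$ is at most $|A|\lambda^t$ in discrete time and $|A|e^{(\lambda-1)t}$ in continuous time.

\subsection{Generalization to other kernels}

Theorems~\ref{thm:trunc} and \ref{thm:regular} are deduced from the following criterion.

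\begin{thm}\label{thm:general}
For every $\lambda>1$ and $\eps>0$ there is a $\delta>0$ with the following property. If a kernel $P$ satisfies
\begin{equation}\label{eq:decay}
\|P\|\le\delta\qquad\text{and}\qquad\|P^t\|\le(\log t)^{-20}\quad\text{for all integers }t\ge2,
\end{equation}
then $\iota(\lambda)-\eps\le s(x)\le\iota(\lambda)$ for all $x\in V$.
\end{thm}

Some decay is necessary, because the epidemic dies out on a disjoint union of finite cliques. The exponent $20$ is not optimized.

The proof builds on the analysis by Zheng and Zhu \cite{ZZ21} of SIR epidemics in a planar array of large villages. They compare the infected fraction with a deterministic recursion of the form $1-\exp(-\text{local average})$, and use its instability at zero to amplify small densities. A block construction extends the comparison to infinite time, and the symmetry of percolation converts a density into a survival probability.

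We follow this plan, except that we have no plane in which to place blocks. Instead, we repeat the large-village comparison at every scale. Suppose that a local statistic of the infected set behaves like the infected fraction in a village model with reproduction number $M$. Then it can be transported along the random walk for about $e^M$ steps, at the cost of a factor two. The region over which it spreads acts as a new and much larger village. After two more generations we obtain a statistic that obeys the same recursion with a reproduction number of order $M^2$.

\subsection{Plan of the paper}

Section~\ref{sec:det} treats the deterministic recursion. In Section~\ref{sec:compare} we define a way of comparing the epidemic with such a recursion and show that the comparison can be iterated. Section~\ref{sec:renorm} contains the renormalization. The four theorems are proved in Section~\ref{sec:proofs}. In Sections~\ref{sec:det}--\ref{sec:renorm}, $\lambda>1$ is fixed.

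\section{The Deterministic Limit Process}\label{sec:det}

For $K>0$ and $x\ge0$, let
\[
\vp_K(x)=1-e^{-Kx}.
\]
Scalar functions act pointwise on functions on $V$. We shall often use the elementary bounds
\begin{gather}
\tfrac12\min(1,Kx)\le\vp_K(x)\le\min(1,Kx)\quad\text{for }x\ge0,\label{eq:e1}\\
\vp_K(x)\ge(1-e^{-K})x\quad\text{for }x\in[0,1],\label{eq:e2}\\
(1-\tfrac12e^{-K})\vp_{2K}(x)\ge\vp_K(x)\quad\text{for }x\in[0,1].\label{eq:e3}
\end{gather}
The last one follows from $\vp_{2K}(x)=\vp_K(x)(1+e^{-Kx})$. For kernels $Q,R$ we have $\|QR\|\le\min(\|Q\|,\|R\|)$. Jensen's inequality gives $f(Qv)\ge Qf(v)$ for concave $f$.

The deterministic process is the iteration of a map
\begin{equation}\label{eq:F}
F(v)=\alpha v+b\,\vp_L(Pv),\qquad \alpha\ge0,\quad b,L>0,\quad \mu:=\alpha+bL>1,
\end{equation}
on bounded nonnegative functions on $V$. The linear term is needed only in continuous time. Define the kernel
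\[
R=\mu^{-1}(\alpha I+bLP),
\]
which commutes with $P$. The next lemma says that the iteration raises an arbitrarily small local density to a fixed level.

\begin{lemma}\label{lem:det}
There is a $c=c(\alpha,b,L)\in(0,1]$ such that for every $K\ge1$ there is a $j=j(\alpha,b,L,K)$ with
\[
F^{j+1}(v)\ge c\,R^j\vp_K(Pv)\qquad\text{for all bounded }v\ge0.
\]
\end{lemma}

\begin{proof}
Let $f=(\mu/L)\vp_L$, and write $f^i$ for its $i$-th iterate. By \eqref{eq:e1} and Jensen's inequality,
\[
Rf(v)=\frac{\alpha}{L}\vp_L(v)+bP\vp_L(v)\le F(v).
\]
Hence $F(R^iw)\ge Rf(R^iw)\ge R^{i+1}f(w)$ for all bounded $w\ge0$. Since $F$ is increasing and $F(v)\ge b\vp_L(Pv)$, induction yields
\[
F^{j+1}(v)\ge R^jf_j(Pv),\qquad\text{where }f_j(x)=f^j(b\vp_L(x)).
\]
The function $f$ is bounded, increasing and strictly concave, with $f(0)=0$ and $f'(0)=\mu>1$. It therefore has a positive fixed point $x_*$ that attracts every positive number. Put $c=\min(1,x_*/2)$, and choose $j$ so that $f_j(1/K)\ge c$. As $f_j$ is increasing and concave, $f_j(x)\ge c\min(1,Kx)\ge c\vp_K(x)$.
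\end{proof}

\section{Comparison with the Limit Process}\label{sec:compare}

\subsection{Comparison at a given resolution}

An \emph{observable} $u$ assigns to every $A\subseteq V$ a function $u(A):V\to[0,\infty)$, measurably in $A$ and with a uniform bound. The basic example is
\[
u_0(A)=\one_A.
\]
Kernels and scalar functions act on $u$ by acting on each $u(A)$. Write $\ip{g}{v}=\sum_xg(x)v(x)$.

For observables $u,v$ and $\eta,T>0$, we say that
\[
u\res{\eta}v\quad\text{in time }T
\]
if, for all $A\subseteq V$ and all summable $g:V\to[0,\eta]$,
\begin{equation}\label{eq:def}
\EE\exp\bigl(-\ip{g}{v(\zeta^A_T)}\bigr)\le\exp\bigl(-\ip{g}{u(A)}\bigr).
\end{equation}
We call $\eta$ the \emph{resolution}, and we omit $T$ when its value is irrelevant. Informally, $v$ at time $T$ is at least $u$ at time $0$, up to fluctuations that disappear on averaging over many more than $1/\eta$ sites. Comparisons of this type are related to the use of avoidance probabilities by Holley and Liggett \cite{HL78}.

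\begin{lemma}\label{lem:rules}
Suppose that $u\res{\eta}v$ in time $T$.
\begin{enumerate}[(i)]
\item If $u'\le u$ and $\eta'\le\eta$, then $u'\res{\eta'}v$ in time $T$.
\item For every kernel $Q$ and $c\in[0,1]$, we have $cQu\res{\eta}cQv$ in time $T$.
\item If $v\res{\eta}w$ in time $T'$, then $u\res{\eta}w$ in time $T+T'$.
\item If also $u'\res{\eta}v'$ in time $T$, then $u+u'\res{\eta/2}v+v'$ in time $T$.
\item For every $A$, we have $\EE v(\zeta^A_T)\ge u(A)$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), apply \eqref{eq:def} to the function $y\mapsto c\sum_xg(x)Q(x,y)$, which is summable and at most $\eta$ because $Q$ is doubly stochastic. Part (iii) is the Markov property. For (iv), use the Cauchy--Schwarz inequality and apply \eqref{eq:def} to $2g$. For (v), take $g=\eta\one_{\{x\}}$ and use Jensen's inequality.
\end{proof}

We shall use (i) and (iii) without comment. In particular, a chain of relations holds at the smallest resolution that occurs in it.

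\subsection{One step of the epidemic}

\begin{lemma}\label{lem:base}
There are constants $\alpha\in[0,1]$, $b_0\in(0,1]$, $L\ge1$ and $\eta_0,h>0$, depending only on $\lambda$, such that $\alpha+b_0L>1$ and, for every kernel $P$,
\[
\alpha u_0+b_0\,\vp_L(Pu_0)\res{\eta_0}u_0\quad\text{in time }h.
\]
\end{lemma}

\begin{proof}
If $I_x$ are independent Bernoulli variables and $0\le g\le\eta<1$, then $1-e^{-g}\ge(1-\eta)g$ gives
\begin{equation}\label{eq:bern}
\EE\exp\Bigl(-\sum_xg(x)I_x\Bigr)\le\exp\Bigl(-(1-\eta)\sum_xg(x)\EE I_x\Bigr).
\end{equation}
In oriented percolation, the events $\{x\in\zeta^A_1\}$ are independent with probabilities $\vp_\lambda(P\one_A(x))$. So we may take $h=1$, $\alpha=0$, $L=\lambda$ and $b_0=1-\eta_0$, with $\eta_0$ small.

For the contact process, let $h$ be small and $\eta_0=h^2$. Let $A'$ consist of the sites of $A$ with no recovery mark in $[0,h]$. Then $\zeta^A_h$ contains $A'$. It also contains every $x\notin A$ that has no recovery mark in $[0,h]$ and receives an arrow from $A'$ during $[0,h]$. Given $A'$, these events for $x\notin A$ are independent. By \eqref{eq:e2}, their probabilities satisfy
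\[
e^{-h}\vp_{\lambda h}(P\one_{A'}(x))\ge e^{-h}(1-e^{-\lambda h})P\one_{A'}(x).
\]
Put $\beta=(1-\eta_0)e^{-h}(1-e^{-\lambda h})$. For summable $g\le\eta_0$, inequality \eqref{eq:bern} gives
\[
\EE\bigl[\exp(-\ip{g}{\one_{\zeta^A_h}})\,\big|\,A'\bigr]\le\exp(-\ip{g'}{\one_{A'}}),
\]
where $g'(y)=g(y)+\beta\sum_{x\notin A}g(x)P(x,y)\le2\eta_0$. A second application of \eqref{eq:bern}, now to $A'$, shows that
\[
\gamma\bigl(u_0+\beta(1-u_0)Pu_0\bigr)\res{\eta_0}u_0\quad\text{in time }h,\qquad\gamma=(1-2\eta_0)e^{-h}.
\]
Since $\gamma(1+\beta)=1+(\lambda-1)h+O(h^2)$, we can fix $h$ with $\gamma(1+\beta)>1$. For $L\ge1$, \eqref{eq:e1} gives
\[
(1-u_0)Pu_0\ge\frac{(1-u_0)\vp_L(Pu_0)}{L}\ge\frac{\vp_L(Pu_0)-u_0}{L}.
\]
We may therefore take $\alpha=\gamma(1-\beta/L)$ and $b_0=\gamma\beta/L$, with $L$ so large that $\alpha+b_0L=\gamma(1+\beta-\beta/L)>1$.
\end{proof}

Every relation below is derived from Lemma~\ref{lem:base} by operations that preserve or add times. Its time is therefore at least $h$.

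\subsection{Passing through the nonlinearity}

By Lemma~\ref{lem:rules}, linear maps preserve the comparison. The next lemma shows that the map $v\mapsto\vp_K(Qv)$ nearly does so too, if $Q$ averages over enough sites. The error is exponentially small in the ``village size'' $\eta/(K\|Q\|)$. The interpolation in the proof is borrowed from the proof of Janson's inequality \cite{Jan90}.

\begin{lemma}\label{lem:nonlin}
Suppose that $u\res{\eta}v$ in time $T$. Let $Q$ be a kernel, let $K>0$, and assume that
\[
\rho:=\exp\Bigl(1-\frac{\eta}{2K\|Q\|}\Bigr)\le1.
\]
Then
\[
(1-\rho)\,\vp_K(Qu)\res{\eta/(4K)}\vp_K(Qv)\quad\text{in time }T.
\]
\end{lemma}

\begin{proof}
Fix $A$ and a summable $g:V\to[0,\eta/(4K)]$. Write $w=u(A)$ and $a=\|Q\|$. For $r\in[0,1]$, let $N=(N_z)_{z\in V}$ consist of independent Poisson variables with means $rg(z)$, independent of $\zeta$. Denote their law and expectation by $\mathbf P_r$ and $\mathbf E_r$. Almost surely $\sum_zN_z<\infty$. Put
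\[
G_N(y)=K\sum_zN_zQ(z,y),\qquad H(N)=\ip{G_N\wedge\eta}{w}.
\]
For every bounded $f\ge0$, the Laplace transform of the Poisson law gives
\[
e^{-\ip{g}{\vp_K(Qf)}}=\mathbf E_1e^{-\ip{G_N}{f}}\le\mathbf E_1e^{-\ip{G_N\wedge\eta}{f}}.
\]
Take $f=v(\zeta^A_T)$, and apply \eqref{eq:def} with the test function $G_N\wedge\eta$ for each fixed $N$. We obtain
\begin{equation}\label{eq:Z}
\EE\exp\bigl(-\ip{g}{\vp_K(Qv(\zeta^A_T))}\bigr)\le Z(1),\qquad Z(r):=\mathbf E_re^{-H(N)}.
\end{equation}

Increasing $N_z$ by one increases $H$ by at least
\[
D_z(N)=K\sum_yQ(z,y)w(y)\one_{\{G_N(y)\le\eta-Ka\}}.
\]
Both $e^{-H(N)}$ and $1-e^{-D_z(N)}$ are bounded decreasing functions of $N$. Differentiating in the Poisson intensity and using Harris' inequality, we get
\begin{equation}\label{eq:Zprime}
-Z'(r)\ge\sum_zg(z)\,\mathbf E_r\bigl[e^{-H}(1-e^{-D_z})\bigr]
\ge Z(r)\sum_zg(z)\,\mathbf E_r\bigl[1-e^{-D_z}\bigr].
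\end{equation}

It remains to check that the indicator in $D_z$ is rarely zero. Since $e^x-1\le(e-1)x$ on $[0,1]$ and the columns of $Q$ sum to one,
\[
\mathbf E_re^{G_N(y)/(Ka)}\le\exp\Bigl(\frac{e-1}{a}\sum_zg(z)Q(z,y)\Bigr)\le\exp\Bigl(\frac{\eta}{2Ka}\Bigr).
\]
By Markov's inequality, $\mathbf P_r(G_N(y)>\eta-Ka)\le\rho$. Hence $\mathbf E_rD_z\ge(1-\rho)KQw(z)$. As $0\le D_z\le KQw(z)$, concavity of $1-e^{-x}$ implies
\[
\mathbf E_r\bigl[1-e^{-D_z}\bigr]\ge(1-\rho)\vp_K(Qw(z)).
\]
Insert this into \eqref{eq:Zprime} and integrate from $Z(0)=1$. The result is $Z(1)\le\exp(-(1-\rho)\ip{g}{\vp_K(Qw)})$, and \eqref{eq:Z} completes the proof.
\end{proof}

\section{Renormalization}\label{sec:renorm}

We now look for observables $u$ and kernels $Q$ with $\vp_M(Qu)\res{\eta}u$. This relation says that $u$ evolves at least like a village model with reproduction number $M$.

\subsection{The first scale}

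\begin{prop}\label{prop:first}
For every $M\ge1$ there are $K\ge1$ and $\eta,\delta>0$, depending only on $M$ and $\lambda$, such that the following holds whenever $\|P\|\le\delta$. The observable $u=\vp_K(Pu_0)$ satisfies
\[
\vp_M(Qu)\res{\eta}u
\]
for a kernel $Q$ with $\|Q^t\|\le\|P^t\|$ for all $t\ge1$.
\end{prop}

\begin{proof}
Take the constants of Lemma~\ref{lem:base}, fix $b<b_0$ with $\alpha+bL>1$, and define $F$ by \eqref{eq:F}. We claim that for each $i\ge1$ there is an $\eta^{(i)}>0$, depending only on $i$ and $\lambda$, such that
\begin{equation}\label{eq:iterate}
F^i(u_0)\res{\eta^{(i)}}u_0\quad\text{in time }ih,
\end{equation}
provided $\|P\|$ is small enough in terms of $i$ and $\lambda$.

For $i=1$ this is Lemma~\ref{lem:base}. Assume \eqref{eq:iterate}, and write $w=F^i(u_0)$. If $\|P\|$ is small enough, Lemma~\ref{lem:nonlin} applies with $\rho\le1-b/b_0$. Together with Lemma~\ref{lem:rules}(ii), it gives
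\[
b\,\vp_L(Pw)\res{\eta^{(i)}/(4L)}b_0\,\vp_L(Pu_0)\qquad\text{and}\qquad\alpha w\res{\eta^{(i)}}\alpha u_0,
\]
both in time $ih$. Add these relations by Lemma~\ref{lem:rules}(iv) and compose with Lemma~\ref{lem:base}. This proves the claim for $i+1$.

Let $c$ be as in Lemma~\ref{lem:det}, put $K=2M/c$, and take the corresponding $j$. By that lemma and \eqref{eq:iterate},
\[
cR^ju\res{\eta^{(j+1)}}u_0.
\]
Apply Lemma~\ref{lem:nonlin} with the kernel $P$ and the constant $K$, decreasing $\delta$ so that $\rho\le e^{-M}/2$. With $Q=PR^j$ and $\eta=\eta^{(j+1)}/(4K)$, we get
\[
(1-\tfrac12e^{-M})\,\vp_{2M}(Qu)\res{\eta}u.
\]
Now use \eqref{eq:e3}. Finally, $Q^t=P^tR^{jt}$, so $\|Q^t\|\le\|P^t\|$.
\end{proof}

\subsection{From one scale to the next}

\begin{prop}\label{prop:step}
Let $M\ge2^{28}$ and $t=\lfloor e^M/2\rfloor$. Suppose that $u$ is an observable with values in $[0,1]$, that $Q$ is a kernel, and that
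\[
\vp_M(Qu)\res{\eta}u,\qquad\|Q\|\le\eta M^{-4}.
\]
Put $v=\vp_{M^2/8}(Q^tu)$. Then
\begin{align}
\tfrac12\vp_M(\tfrac12Q^tu)&\res{\eta/(4M)}u,\label{eq:s1}\\
(1-2e^{-M/4})\,Qv&\res{\eta/(16M^2)}u.\label{eq:s2}
\end{align}
If moreover $\|Q^t\|\le\eta M^{-7}$, then
\begin{equation}\label{eq:s3}
\vp_{M^2/32}(Q^{t+1}v)\res{\eta/(8M^4)}v.
\end{equation}
\end{prop}

\begin{proof}
\emph{Transport.} By \eqref{eq:e2}, we have $(1-e^{-M})Qu\res{\eta}u$. Lemma~\ref{lem:rules}(ii) and (iii) allow us to iterate this relation with no loss of resolution. Since $(1-e^{-M})^{t-1}\ge1/2$,
\begin{equation}\label{eq:transport}
\tfrac12Q^{t-1}u\res{\eta}u.
\end{equation}

\emph{First generation.} Apply Lemma~\ref{lem:nonlin} to \eqref{eq:transport}, with the kernel $Q$ and the constant $M$. Here $\rho\le\exp(1-M^3/2)\le1/2$, so
\[
w:=\tfrac12\vp_M(\tfrac12Q^tu)\res{\eta/(4M)}\vp_M(Qu)\res{\eta}u.
\]
This is \eqref{eq:s1}.

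\emph{Second generation.} Apply Lemma~\ref{lem:nonlin} to \eqref{eq:s1}, again with $Q$ and $M$. Now $\rho\le\exp(1-M^2/8)\le e^{-M/4}$, so
\[
(1-e^{-M/4})\,\vp_M(Qw)\res{\eta/(16M^2)}\vp_M(Qu)\res{\eta}u.
\]
By \eqref{eq:e1}, $Mw\ge\min(M/4,\,M^2Q^tu/8)$. Therefore
\[
\vp_M(w)\ge\min(1-e^{-M/4},\,v)\ge(1-e^{-M/4})v.
\]
Jensen's inequality gives $\vp_M(Qw)\ge Q\vp_M(w)$, and \eqref{eq:s2} follows.

\emph{The new village.} By \eqref{eq:s2}, we have $\frac12Qv\res{\eta/(16M^2)}u$. Apply Lemma~\ref{lem:nonlin} to this relation, with the kernel $Q^t$ and the constant $M^2/8$. The new resolution is $\eta/(8M^4)$, and
\[
\rho=\exp\Bigl(1-\frac{\eta}{4M^4\|Q^t\|}\Bigr)\le\exp(1-M^3/4)\le\tfrac12e^{-M^2/32}.
\]
We obtain
\[
(1-\tfrac12e^{-M^2/32})\,\vp_{M^2/16}(Q^{t+1}v)\res{\eta/(8M^4)}\vp_{M^2/8}(Q^tu)=v.
\]
Inequality \eqref{eq:e3} now yields \eqref{eq:s3}.
\end{proof}

To iterate, fix $M_1\ge2^{28}$. Let $K$, $\eta_1$, $Q_1$ and $u_1=\vp_K(Pu_0)$ be given by Proposition~\ref{prop:first} with $M=M_1$. For $i\ge1$ define
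\begin{gather*}
t_i=\lfloor e^{M_i}/2\rfloor,\qquad M_{i+1}=M_i^2/32,\qquad\eta_{i+1}=\eta_i/(8M_i^4),\\
Q_{i+1}=Q_i^{t_i+1},\qquad u_{i+1}=\vp_{M_i^2/8}(Q_i^{t_i}u_i).
\end{gather*}
The ratio of $\eta_{i+1}M_{i+1}^5$ to $\eta_iM_i^5$ is $M_i/2^{28}\ge1$. Hence
\begin{equation}\label{eq:eta}
\eta_i\ge\eta_1M_i^{-5}.
\end{equation}
Each $Q_i$ is a power of $Q_1$, so $\|Q_i^t\|\le\|P^t\|$. For $i\ge1$ we have $u_i(\emptyset)=0$, while $u_i(V)$ is a constant function. By induction its value is at least $1/2$, and it therefore tends to one as $i\to\infty$.

\begin{cor}\label{cor:levels}
There is a $\delta=\delta(\lambda,M_1)>0$ with the following property. Let $k\ge1$, and suppose that $\|P\|\le\delta$ and $\|P^{t_i}\|\le(\log t_i)^{-20}$ for all $i<k$. Then
\begin{align}
\vp_{M_i}(Q_iu_i)&\res{\eta_i}u_i\quad\text{and}\quad\|Q_i\|\le\eta_iM_i^{-4}&&\text{for }1\le i\le k,\label{eq:level}\\
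(1-2e^{-M_i/4})\,Q_iu_{i+1}&\res{\eta_{i+1}}u_i&&\text{for }1\le i<k.\label{eq:down}
\end{align}
\end{cor}

\begin{proof}
Take $\delta$ small enough for Proposition~\ref{prop:first}, and such that $\delta\le\eta_1M_1^{-9}$ and $2^{18}\delta^{1/10}\le\eta_1$. Then \eqref{eq:level} holds for $i=1$. Suppose that it holds for some $i<k$. Since $\log t_i\ge M_i/2$,
\[
\|Q_i^{t_i}\|\le\min\bigl(\delta,(M_i/2)^{-20}\bigr)\le\delta^{1/10}(M_i/2)^{-18}\le\eta_1M_i^{-18}.
\]
By \eqref{eq:eta} and $M_{i+1}\le M_i^2$, the right side is at most both $\eta_iM_i^{-7}$ and $\eta_{i+1}M_{i+1}^{-4}$. Also $\|Q_{i+1}\|\le\|Q_i^{t_i}\|$. Proposition~\ref{prop:step} now gives \eqref{eq:down} for $i$ and \eqref{eq:level} for $i+1$.
\end{proof}

\section{Survival Probability and Extinction Time}\label{sec:proofs}

We begin with the general criterion.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The upper bound was noted in Section~\ref{ssec:perc}. For the lower bound, we may assume $\eps<\min(\iota,1/2)$, and it suffices to prove $s(x)\ge\iota-4\eps$.

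\emph{Survival from a Poisson cloud.} Choose $M_1\ge2^{28}$ with $4e^{-M_1/4}\le\eps$. If $\delta$ in \eqref{eq:decay} is small enough, Corollary~\ref{cor:levels} applies for every $k$. Composing the relations \eqref{eq:down} by Lemma~\ref{lem:rules}(ii) and (iii), we find
\[
\prod_{i<k}(1-2e^{-M_i/4})\;Q_1\cdots Q_{k-1}u_k\res{\eta_k}u_1
\]
in some time $T_k\ge(k-1)h$. The product is at least $1-4e^{-M_1/4}\ge1-\eps$. Since $u_k(V)$ is constant and tends to one, Lemma~\ref{lem:rules}(v) gives
\begin{equation}\label{eq:density}
\liminf_{k\to\infty}\EE\,u_1(\zeta^V_{T_k})(z)\ge1-\eps\qquad\text{for every }z\in V.
\end{equation}
Let $B_z$ be the set of points of an independent Poisson process on $V$ with intensity $KP(z,\cdot)$. Then $u_1(A)(z)=\PP(B_z\cap A\neq\emptyset)$ for every $A$. By the duality \eqref{eq:dual}, the expectation in \eqref{eq:density} equals $\PP(\xi^{B_z}_{T_k}\neq\emptyset)$. As $T_k\to\infty$, we conclude that $\EE s(B_z)\ge1-\eps$.

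Choose $m$ so that a Poisson$(K)$ variable exceeds $m$ with probability at most $\eps$. By monotonicity, if $B$ is formed by $m$ independent samples from $P(z,\cdot)$, then
\begin{equation}\label{eq:cloud}
\EE s(B)\ge1-2\eps.
\end{equation}
The number $m$ depends only on $\lambda$ and $\eps$.

\emph{Survival from one individual.} Construct $\xi^{\{x\}}$ from the branching process as in Section~\ref{ssec:perc}. Let $\sigma$ be the first integer time at which $m$ living individuals of the branching process are siblings. In one unit of time, any living individual has a fixed positive probability of producing such a group. Hence $\sigma<\infty$ almost surely on the event that the branching process survives.

The law of the genealogy, including the birth and death times, does not depend on $P$. So there is an $n_0=n_0(\lambda,\eps)$ such that the event
\[
E=\{\sigma<\infty\text{ and at most }n_0\text{ individuals have appeared by time }\sigma\}
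\]
has probability at least $\iota-\eps$. On $E$, select $m$ living siblings at time $\sigma$ using only the genealogy up to that time, and let $B$ be the set of their positions. Given this genealogy and the position $z$ of their parent, the positions are independent samples from $P(z,\cdot)$. Thus \eqref{eq:cloud} gives $\EE[\one_Es(B)]\ge(\iota-\eps)(1-2\eps)$.

Given the genealogy and all earlier positions, a newborn lands on any prescribed site with probability at most $\delta$. The probability that $E$ occurs and two individuals born by time $\sigma$, counting the ancestor, have the same position is therefore at most $n_0^2\delta$. On the rest of $E$ no birth has been suppressed, so $\xi^{\{x\}}_\sigma\supseteq B$. By the strong Markov property,
\[
s(x)\ge(\iota-\eps)(1-2\eps)-n_0^2\delta,
\]
which is at least $\iota-4\eps$ for small $\delta$.
\end{proof}

For the truncation problem we use the Kolmogorov--Rogozin inequality \cite{Rog61}. It states that, for independent real random variables $X_1,\dots,X_t$ and $\ell>0$,
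\[
\mathcal Q(X_1+\dots+X_t;\ell)\le C\Bigl(\sum_{i=1}^t\bigl(1-\mathcal Q(X_i;\ell)\bigr)\Bigr)^{-1/2},
\]
where $\mathcal Q(X;\ell)=\sup_x\PP(x\le X\le x+\ell)$ and $C$ is an absolute constant.

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
Fix $\lambda>1$ and $\eps>0$, and take $\delta$ from Theorem~\ref{thm:general}. Decrease it so that $\delta\le1/2$ and
\begin{equation}\label{eq:KR}
\min(\delta,2C/\sqrt t)\le(\log t)^{-20}\qquad\text{for all }t\ge2.
\end{equation}
Since $\sum_y\min(p_y,\lambda\delta)=\infty$, there is a finitely supported probability distribution $\nu$ on $\Z^d$ with
\[
\lambda\nu(y)\le\min(p_y,\lambda\delta)\qquad\text{for all }y.
\]
The kernel $P(x,y)=\nu(y-x)$ has $\|P\|\le\delta$. Map $\Z^d$ into $\mathbb R$ by an injective homomorphism, and take $\ell$ smaller than all gaps in the image of the support of $\nu$. The Kolmogorov--Rogozin inequality gives $\|P^t\|\le2C/\sqrt t$. By \eqref{eq:KR}, condition \eqref{eq:decay} holds.

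We have $1-e^{-\lambda\nu(y)}\le\lambda\nu(y)\le p_y$. So, once $k$ exceeds the range of $\nu$, the $k$-truncated model dominates the model with parameters $P$ and $\lambda$. Hence $\liminf_kq_k\ge\iota(\lambda)-\eps$. Let $\eps\to0$ and $\lambda\to\infty$.
\end{proof}

For the remaining two theorems we need a crude form of the standard heat kernel bound on graphs. Its proof, by the usual argument of Nash, is given at the end of the section.

\begin{lemma}\label{lem:heat}
On a connected $\Delta$-regular graph with $n\le\infty$ vertices,
\[
\|P^t\|\le\max(4/n,\,2t^{-1/4})\qquad\text{for all }t\ge2.
\]
\end{lemma}

Since also $\|P^t\|\le1/\Delta$, it follows that for all sufficiently large $\Delta$,
\begin{equation}\label{eq:heat}
\|P^t\|\le\max\bigl(4/n,\,(\log t)^{-20}\bigr)\qquad\text{for all }t\ge2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Here $n=\infty$ and $\|P\|=1/\Delta$. By \eqref{eq:heat}, Theorem~\ref{thm:general} applies when $\Delta$ is large.
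\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Part (i) follows by integrating $\PP(\tau>t)\le\min(1,\EE|\xi^V_t|)$, using the bounds in Section~\ref{ssec:perc}.

For (ii), note that $P$ is symmetric, so $\xi$ and $\zeta$ have the same law. As $n>\Delta$, we may assume that $n$ is large in terms of $\lambda$. Take $M_1=2^{28}$, and let $k$ be the first index with $M_k\ge10\log n$. Then $M_k\le4(\log n)^2$. For $i<k$ we have $\log t_i\le10\log n$, and hence $4/n\le(\log t_i)^{-20}$. By \eqref{eq:heat}, Corollary~\ref{cor:levels} applies up to level $k$.

Write $u=u_k$, $M=M_k$, $Q=Q_k$ and $t=t_k$. By \eqref{eq:level} and \eqref{eq:s1},
\begin{equation}\label{eq:top}
w:=\tfrac12\vp_M(\tfrac12Q^tu)\res{\eta'}u\quad\text{in some time }T\ge h,
\end{equation}
where $\eta'=\eta_k/(4M)$. By \eqref{eq:eta}, $\eta'\ge c(\lambda)(\log n)^{-12}$.

Let a bar denote the average over $V$. Since $t\ge n^{10}/4$, Lemma~\ref{lem:heat} gives $\|Q^t\|\le4/n$. The function $Q^tu(A)$ therefore has average $\bar u(A)$ and is at most $4\bar u(A)$ everywhere. If $\bar u(A)\ge1/32$, concavity of $\vp_M$ implies
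\[
\bar w(A)\ge\tfrac18\vp_M(2\bar u(A))\ge\tfrac1{16}.
\]
Use \eqref{eq:top} with the constant test function $g=\eta'$. By Markov's inequality, whenever $\bar u(A)\ge1/32$,
\[
\PP\bigl(\bar u(\zeta^A_T)<1/32\bigr)\le e^{\eta'n/32}\,e^{-\eta'n/16}=e^{-\eta'n/32}.
\]
Recall that $\bar u(V)\ge1/2$ and $\bar u(\emptyset)=0$. The Markov property and a union bound give
\[
\PP(\tau\le jT)\le j\,e^{-\eta'n/32}\qquad\text{for all integers }j\ge1.
\]
Take $j=\lceil h^{-1}\exp(n/(\log n)^{13})\rceil$. For large $n$, the right side is at most $\exp(-n/(\log n)^{13})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
Join $y$ and $z$ whenever $P^2(y,z)>0$, in which case $P^2(y,z)\ge\Delta^{-2}$. The resulting graph is either connected or has the two sides of a bipartition as its components. By regularity, each component has at least $n/2$ vertices.

Fix $x$, and let $f_t=P^t(\cdot,x)$, $e_t=\sum_yf_t(y)^2$ and $m_t=\max f_t$. Since $\sum_yf_t(y)=1$, we have $e_t\le m_t$ and $|\{f_t>m_t/2\}|<2/m_t$. If $e_t>4/n$, this set has fewer than $n/2$ elements. So the new graph contains a self-avoiding path with at most $2/m_t$ edges from a maximizer of $f_t$ to a vertex where $f_t\le m_t/2$. Applying the Cauchy--Schwarz inequality along this path,
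\[
e_t-e_{t+1}=\sum_{\{y,z\}}P^2(y,z)\bigl(f_t(y)-f_t(z)\bigr)^2
\ge\frac1{\Delta^2}\cdot\frac{(m_t/2)^2}{2/m_t}\ge\frac{e_t^3}{8\Delta^2}.
\]
By convexity, $e_{t+1}^{-2}\ge e_t^{-2}+1/(4\Delta^2)$ as long as $e_t>4/n$. The sequence $e_t$ is nonincreasing, so $e_t\le\max(4/n,2\Delta/\sqrt t)$ for all $t\ge1$.

Symmetry of $P$ and the Cauchy--Schwarz inequality give the same bound for $\|P^{2t}\|$. As $\|P^t\|$ is nonincreasing and $\lfloor t/2\rfloor\ge t/3$ for $t\ge2$, we obtain $\|P^t\|\le\max(4/n,4\Delta/\sqrt t)$. Finally, $\|P^t\|\le1/\Delta$ and $\min(1/\Delta,4\Delta/\sqrt t)\le2t^{-1/4}$.
\end{proof}

\end{document}
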